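\documentclass{amsart}
\usepackage{amscd,amssymb}
\numberwithin{equation}{subsection}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newenvironment{rem}{\vspace{3mm}\noindent{\bf Remark.}}{\vspace{3mm}}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Sph}{\mathbb S}
\newcommand{\OO}{\mathcal O}
\newcommand{\PP}{\mathcal P}
\newcommand{\CC}{\mathcal C}
\newcommand{\DD}{\mathcal D}
\newcommand{\EE}{\mathcal E}
\newcommand{\Au}{\mathcal A}
\newcommand{\BB}{\mathcal B}
\newcommand{\La}{\Lambda}
\newcommand{\Ga}{\Gamma}
\newcommand{\ot}{\otimes}
\newcommand{\ra}{\rightarrow}
\newcommand{\wt}{\widetilde}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Map}{Map}
\DeclareMathOperator{\Fun}{Fun}
\DeclareMathOperator{\Add}{Add}
\DeclareMathOperator{\Proj}{Proj}
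\DeclareMathOperator{\Mod}{Mod}
\DeclareMathOperator{\Perf}{Perf}
\DeclareMathOperator{\QCoh}{QCoh}
\DeclareMathOperator{\Def}{Def}
\DeclareMathOperator{\Lift}{Lift}
\DeclareMathOperator{\Diff}{Diff}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\HH}{HH}
\DeclareMathOperator{\id}{id}

\title{B-fields and spherical liftings of abelian varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

Polishchuk observed in \cite{P} that the mirror equivalence of \cite{PZ} brings
to the derived category of an elliptic curve a structure which algebraic geometry
does not suggest: a single-valued refinement of Massey products. Here we study
another structure of the same origin, for abelian varieties of any dimension.
Fukaya products count rigid polygons, and they make sense over the integers (see
\cite{LP}). Since the tangent bundle of a torus is trivial, one expects the moduli
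spaces of polygons of all dimensions to be framed, and the Fukaya category to be
defined over the sphere spectrum $\Sph$ (cf. \cite{AB}, \cite{PS}). On the mirror
side this asks for a lifting to $\Sph$ of the category $\Perf(A)$ of perfect
complexes on an abelian variety.

Mirror symmetry predicts such a lifting only near a maximal degeneration. For toric
varieties it comes from a lifting of the variety itself (see \cite{BH}). In our
case this is impossible in general. A flat lifting of a scheme to $\Sph$ forces a
lifting of Frobenius (see \cite{Sz} and the references there), and an abelian
variety with a lifting of Frobenius is ordinary \cite{MS}. We prove that the
category always lifts nevertheless. Our main result (Theorem \ref{main}) is the
following.

\vspace{2mm}
{\it Let $R$ be a connective $E_\infty$-ring whose higher homotopy groups are
torsion, for example any flat $\Sph$-algebra. Then for every abelian scheme $A$
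over $\pi_0R$ there is a smooth and proper $R$-linear category $\CC$ with
$\CC\ot_R\pi_0R\simeq\Perf(A)$.}
\vspace{2mm}

There is no condition on the reduction of $A$, on its polarizations or on the
residue characteristics. For instance, the theorem applies over the spherical Witt
vectors to an abelian scheme with supersingular reduction. If $A$ has dimension
$g$, the obstruction groups over the spherical Witt vectors are non-zero exactly
for the primes $p\le g$, and as $g$ grows they involve all the stable homotopy
groups of spheres.

We also classify the liftings, and here the mirror torus $T=T^{2g}$ appears. In the
Fukaya category a B-field, that is, a class in $H^2(T,\mathbb C^*)$, changes the
weights of polygons. The analogue over $R$ is a map from $T$ to
$\mathrm B^2GL_1(R)$. We show that in the case of ordinary reduction the liftings
form a torsor under the space of such B-fields which are trivial over $\pi_0R$
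(Theorem \ref{torsor}). For any abelian scheme over $\Z_p$ there are exactly as
many liftings as B-fields (Corollary \ref{count}).

The proof goes as follows. For an ordinary abelian variety in characteristic $p$,
the differential operators on a suitable infinite \'etale covering form a Galois
extension of the structure sheaf with group $\Z_p^{2g}$. This extension has the
Hochschild cohomology of a point, so it plays the role of the universal covering
of $T$. It identifies deformations with B-fields, and these are unobstructed
because a torus is stably a wedge of spheres. We then spread the vanishing of
obstructions over the moduli space of abelian varieties, as in the $q$-expansion
principle. The last step is to find a compact generator for the deformed category.

Over ordinary rings the models for these results are the smoothness of the
deformation space of an abelian variety and the Serre--Tate coordinates
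\cite{Katz}. Brantner and Taelman \cite{BT} extended both to many Calabi--Yau
varieties. What is new here concerns the higher homotopy groups of $R$. We deform
schemes through diagrams of algebras, following Gerstenhaber and Schack \cite{GS}
and Lowen and Van den Bergh \cite{LV}, and we use the methods of Lurie
\cite[ch.~16]{SAG}. We do not construct the Fukaya category over $\Sph$, so we do
not prove a mirror equivalence over $\Sph$. Floer theory serves only as motivation.

Throughout, a {\it ring} is a connective $E_\infty$-ring unless it is called
ordinary, and categories are $\infty$-categories. Limits, tensor products and
$\Hom$ are derived. For a complex $H$ we write $\Omega^\infty H$ for the underlying
space, so that $\pi_j\Omega^\infty H[m]=H^{m-j}$.

\section{Deformations of diagrams of algebras}

\subsection{General construction}\label{gen}(cf. \cite{SAG}, ch.~16)
Let $R_0$ be an ordinary commutative ring. A {\it thickening} of $R_0$ is a ring
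$R$ with a map to $R_0$ such that $\pi_0R\ra R_0$ is surjective with nilpotent
kernel. Let $M$ be an ordinary $R_0$-module and let $n\ge0$. An {\it elementary
extension} $R'\ra R$ of type $(M,n)$ is a cartesian square of thickenings
\begin{equation}\label{square}
\begin{CD}
R' @>>> R_0\\
@VVV @VVV\\
R @>>> R_0\oplus M[n+1]
\end{CD}
\end{equation}
whose right arrow is the zero section of the trivial square-zero extension.

Suppose that $R'$ is $n$-truncated and $\pi_*R'\ra\pi_*R$ is surjective, with kernel
an $R_0$-module $M$ placed in degree $n$. Then $R'\ra R$ fits into such a square
(\cite{HA}, 7.4.1.26--7.4.1.29). Hence every truncated thickening is obtained from
$R_0$ by a finite chain of elementary extensions which are surjective on homotopy
groups. For $R_0=\pi_0R$ the map $\tau_{\le n}R\ra\tau_{\le n-1}R$ is elementary of
type $(\pi_nR,n)$, and the square is functorial in $R$.

For a connective associative algebra $\EE$ let $\Proj(\EE)$ be the category of
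retracts of finite free $\EE$-modules. Let $\Add(R)$ be the category of small
idempotent complete additive categories which are modules over $\Proj(R)$. In such
a category the morphisms between two objects form a connective $R$-module. To make
a base change one tensors these modules and takes the idempotent completion.

\begin{lem}\label{patch}
The functor $\Add$ takes (\ref{square}) to a cartesian square, and
$\Add(R)=\lim_n\Add(\tau_{\le n}R)$.
\end{lem}

\begin{proof}
Both assertions hold for the categories of connective modules (\cite{SAG},
16.2.0.2 and 19.2.1.5). The functor from $\Add(R')$, resp. $\Add(R)$, to compatible
systems of categories has a right adjoint, which sends a system to its limit. By the
assertion for modules the unit and the counit are fully faithful functors. On
homotopy categories, each base change functor involved is full with nilpotent
kernel. Therefore isomorphisms and idempotents lift along it, and so do objects. It
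follows that the unit and the counit are essentially surjective.
\end{proof}

Let $J$ be a small category and let $\La=(\La_i)_{i\in J}$ be a diagram of ordinary
flat associative $R_0$-algebras. For a thickening $R$ we denote by $\Def_\La(R)$ the
space of functors $\PP:J\ra\Add(R)$ equipped with an equivalence between
$\PP\ot_RR_0$ and the functor $i\mapsto\Proj(\La_i)$. For a $\La_i$-bimodule $N$ let
$\HH(\La_i,N)$ be the Hochschild cochain complex over $R_0$. For a diagram $N$ of
bimodules set
$$\HH(\La,N)=\lim_{i\ra j}\HH(\La_i,N_j),$$
where the limit is over the twisted arrow category of $J$.

\begin{lem}\label{tangent}
One has $\Def_\La(R_0\oplus M[n])\simeq\Omega^\infty\HH(\La,\La\ot M)[n+2]$. An
elementary extension of type $(M,n)$ gives a fibre sequence
\begin{equation}\label{fib}
\Def_\La(R')\ra\Def_\La(R)\stackrel{o}{\ra}\Omega^\infty\HH(\La,\La\ot M)[n+3].
\end{equation}
\end{lem}

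\begin{proof}
By Lemma \ref{patch} the functor $\Def_\La$ takes (\ref{square}) to a cartesian
square, and $\Def_\La(R_0)$ is contractible. So the second assertion follows from
the first. Also $\Def_\La(R_0\oplus M[n])=\Omega^2\Def_\La(R_1)$, where
$R_1=R_0\oplus M[n+2]$. This double loop space consists of the automorphisms of the
identity of the trivial deformation over $R_1$, trivialized over $R_0$. By the usual
formula for mapping spaces in a functor category, it is the limit over $i\ra j$ of
the spaces of automorphisms of the $(\La_i\ot R_1,\La_j\ot R_1)$-bimodule
$\La_j\ot R_1$, trivialized over $R_0$. The latter space is
$\Omega^\infty\HH(\La_i,\La_j\ot M)[n+2]$.
\end{proof}

By construction, (\ref{fib}) is compatible with restriction of diagrams and with
morphisms of squares (\ref{square}), including those which change $R_0$. The tensor
product of deformations induces the map $(a,b)\mapsto a\ot1+1\ot b$ on Hochschild
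complexes.

Thus a map $y:Y\ra\Def_\La(R)$ has an obstruction class $o(y)$ in the
$(n+3)$-rd cohomology of $Y$ with coefficients in $\HH(\La,\La\ot M)$. The map lifts
to $R'$ if and only if $o(y)=0$. In this case the homotopy classes of liftings form
a torsor under the $(n+2)$-nd cohomology.

\subsection{The case of a scheme}
Let $X$ be a smooth, separated and quasi-compact scheme over $R_0$. By an {\it atlas}
of $X$ we mean a finite poset $P$ with joins and an affine open covering
$(U_\sigma)_{\sigma\in P}$ such that $U_{\sigma\vee\tau}=U_\sigma\cap U_\tau$. For
example, a finite affine covering gives an atlas indexed by the non-empty sets of
its members. Atlases are stable under products and base change.

The join map from non-empty subsets of $P$ to $P$ is a left adjoint, so pull-back
along it does not change limits. Hence Zariski descent gives
$\QCoh(X)=\lim_P\QCoh(U_\sigma)$. We denote by $\OO$ the diagram
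$\sigma\mapsto\OO(U_\sigma)$ and set $\Def_X=\Def_\OO$. Let $\HH(X)$ be the complex of
endomorphisms of the identity functor of $\QCoh(X)$ over $R_0$.

\begin{lem}\label{scheme}
One has $\HH(\OO,\OO\ot M)\simeq\HH(X)\ot M$. Up to equivalence, the functor $\Def_X$
does not depend on the atlas.
\end{lem}

\begin{proof}
Let $r_\tau$ be the restriction functor from $X$ to $U_\tau$, and $r_{\sigma\tau}$ the
one from $U_\sigma$ to $U_\tau$. Since $r_\sigma$ is a localization,
$$\HH(\OO(U_\sigma),\OO(U_\tau)\ot M)=\Hom(r_{\sigma\tau},r_{\sigma\tau}\ot M)
=\Hom(r_\tau,r_\tau\ot M).$$
Pull-back along the projection $(\sigma\le\tau)\mapsto\tau$ does not change limits.
Indeed, its comma category over $\rho$ is the twisted arrow category of
$P_{\le\rho}$, which is contractible. So we obtain
$\lim_\tau\Hom(r_\tau,r_\tau\ot M)=\Hom(\id,\id\ot M)$. This is $\HH(X)\ot M$, because
the structure sheaf of the diagonal is perfect.

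Two atlases $P$ and $P'$ are contained in a third one, indexed by
$P\sqcup P'\sqcup(P\times P')$. By the first assertion and (\ref{fib}), the
restriction maps between the spaces of deformations are equivalences for truncated
$R$. The general case follows from Lemma \ref{patch}.
\end{proof}

\begin{lem}\label{free}
Let $A$ be an abelian scheme of relative dimension $g$ over $R_0$. Then $\HH^m(A)$ is
a projective $R_0$-module of rank $\binom{2g}{m}$, and its formation commutes with
base change.
\end{lem}

\begin{proof}
The multiplicative spectral sequence $H^a(A,\bigwedge^bT_A)\Rightarrow\HH^{a+b}(A)$
starts from the exterior algebra on $H^1(A,\OO)\oplus\operatorname{Lie}A$. The only
possible differential on the generators goes from $\operatorname{Lie}A$ to
$H^2(A,\OO)$. It vanishes, since the map $H^*(A,\OO)\ra\HH^*(A)$ is split by evaluation
on the object $\OO_A$. So the spectral sequence degenerates. A bounded complex with
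projective cohomology is the sum of its cohomology modules, which gives the last
assertion.
\end{proof}

\section{Ordinary abelian varieties and the mirror torus}

In this section $A$ is an ordinary abelian variety of dimension $g$ over an
algebraically closed field $k$ of characteristic $p$. We fix an atlas $P$ of $A$.

\subsection{A Galois extension of the structure sheaf}
The iterated Verschiebungs $A_m=A^{(p^m)}\ra A$ form a tower of \'etale coverings with
Galois group $\Ga'\simeq\Z_p^g$. For an affine open $U\subset A$ let $\OO_m(U)$ be the
ring of functions on its preimage in $A_m$, and let $\wt\OO(U)=\bigcup_m\OO_m(U)$. We
write $\Diff(C)$ for the full ring of differential operators on a smooth $k$-algebra
$C$, so that $\Diff(C)=\bigcup_r\End_{C^{p^r}}(C)$. Differential operators extend
uniquely along \'etale maps, and we set
$$\DD(U)=\bigcup_m\Diff(\OO_m(U)).$$

All the $A_m$ have the same formal group $\widehat{\mathbb G}_m^g$. Let
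$\Ga''\simeq\Z_p^g$ be its group of characters. The Hopf algebra $\mathcal H$ of
invariant differential operators is the continuous dual of $k[[\Ga'']]$. In other
words, it is the algebra of locally constant functions $h:\Ga''\ra k$ with the
coproduct $\Delta h(x,y)=h(x+y)$. We have
$$\DD(U)=\wt\OO(U)\ot_k\mathcal H,\qquad h\cdot a=\sum h_{(1)}(a)\,h_{(2)}.$$
The translation $t_\gamma$ by $\gamma\in\Ga''$ is an algebra automorphism of
$\mathcal H$, and $\Delta t_\gamma=(1\ot t_\gamma)\Delta$. Hence $1\ot t_\gamma$ is an
algebra automorphism of $\DD(U)$. Together with the deck transformations this gives
an action of $\Ga=\Ga'\times\Ga''$ on the diagram of algebras $\DD$, trivial on the
subdiagram $\OO$.

Let $L\simeq\Z^{2g}$ be the subgroup generated by a basis of $\Ga$. Its classifying
space $T=\mathrm BL$ is a torus of dimension $2g$. We denote derived invariants by
the superscript $hL$.

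\begin{lem}\label{galois}
The map $\OO\ra\DD^{hL}$ is an equivalence.
\end{lem}

\begin{proof}
The cohomology of $L$ is computed by a finite Koszul complex, so we may make the
faithfully flat base change $\OO(U)\ra\wt\OO(U)$. It turns $\DD(U)$ into the module of
locally constant functions $\Ga\ra\wt\OO(U)$, on which $L$ acts by translations. By
the K\"unneth formula it remains to consider the operator $h(x)\mapsto h(x+1)-h(x)$
on locally constant functions $\Z_p\ra k$. The functions $\binom xi$ form a basis of
this space. So the operator is surjective and its kernel consists of the constants.
\end{proof}

\begin{lem}\label{point}
The maps $k\ra\HH(\DD,\DD)\ra\HH(\OO,\DD)$ are equivalences.
\end{lem}

\begin{proof}
First we claim that for an \'etale map $C\ra C'$ of smooth $k$-algebras
\begin{equation}\label{poincare}
\HH(C,\Diff(C'))=C'.
\end{equation}
The question is local on $\Spec C$, so we may choose \'etale coordinates $x_i$. Every
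element of $\Diff(C')$ is killed by a power of the ideal of the diagonal in $C\ot C$.
Near the diagonal this ideal is generated by the regular sequence
$x_i\ot1-1\ot x_i$. So the left-hand side is the Koszul complex of the operators
$[\,\cdot\,,x_i]$ on $\Diff(C')=\bigoplus_\alpha C'\partial^{[\alpha]}$, where the
$\partial^{[\alpha]}$ are the divided derivatives. Since
$[\partial^{[\alpha]},x_i]=\partial^{[\alpha-e_i]}$, this complex is a resolution of
$C'$.

Now let $q=p^m$ and $\DD_m=\End_{\OO_m^q}(\OO_m)$, where the superscript denotes the
subring of $q$-th powers. These diagrams increase with $m$, their union is $\DD$, and
$\DD_0=\OO$. For $\sigma\le\tau$ and $l\ge m$ put
$$V=\OO_m(U_\sigma),\qquad C=V^q,\qquad C'=\OO_l(U_\tau)^q.$$
Then $V$ is a finitely generated projective $C$-module and $\DD_m(U_\sigma)=\End_C(V)$.
Since $V\ra\OO_l(U_\tau)$ is \'etale, we have $\OO_l(U_\tau)=V\ot_CC'$. Therefore
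$$\Diff(\OO_l(U_\tau))=V\ot_C\Diff(C')\ot_CV^\vee.$$
Apply Morita invariance and (\ref{poincare}), and pass to the colimit over $l$, which
is allowed because $C$ is smooth. We find that $\HH(\DD_m(U_\sigma),\DD(U_\tau))$ is
the subring $\wt\OO(U_\tau)^q$ of $\DD(U_\tau)$, placed in degree $0$. As in Lemma
\ref{scheme} it follows that
$$\HH(\DD_m,\DD)=\lim_\tau\wt\OO(U_\tau)^q.$$

As a complex of abelian groups this is $\varinjlim_lR\Ga(A_l,\OO)$. The Verschiebung is
dual to the Frobenius isogeny, so it acts by zero on $H^1(\OO)$, and hence on
$H^i(\OO)$ for all $i>0$. Thus $k\ra\HH(\DD_m,\DD)$ is an equivalence for every $m$. It
remains to note that $\HH(\DD,\DD)=\lim_m\HH(\DD_m,\DD)$.
\end{proof}

\subsection{B-fields}
We call a thickening $R$ of $k$ {\it Artinian} if $\bigoplus_i\pi_iR$ has finite length
over $\pi_0R$. Let $\mathfrak m$ be the maximal ideal of $\pi_0R$. Let $K(R)=\Def_k(R)$
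be the space of deformations of the diagram consisting of the single algebra $k$.
Every such deformation is equivalent to $\Proj(R)$, so $K(R)$ is the fibre of the map
$\mathrm B^2GL_1(R)\ra\mathrm B^2k^*$. It is an infinite loop space under the tensor
product, and its non-zero homotopy groups are
$$\pi_2K(R)=1+\mathfrak m,\qquad\pi_{i+2}K(R)=\pi_iR\quad(i>0).$$
We define the group of {\it B-fields} to be $\BB(R)=\Map(T,K(R))$.

\begin{prop}\label{bfield}
The group $\BB(R)$ acts on $\Def_A(R)$, functorially in the Artinian ring $R$. If
$\Def_A(R)$ is non-empty then it is a torsor under this action.
\end{prop}

\begin{proof}
The action of $L$ makes $\DD$ into a diagram $\DD_T$ indexed by $P\times T$. Let
$T^\triangleleft$ be obtained from $T$ by adding an initial object. The inclusion
$\OO\subset\DD$ defines a diagram $\La$ indexed by $P\times T^\triangleleft$, and we have
the restriction maps
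\begin{equation}\label{zigzag}
\Def_A(R)\leftarrow\Def_\La(R)\ra\Def_{\DD_T}(R).
\end{equation}
Separating the three kinds of arrows in $T^\triangleleft$ we get
$$\HH(\La,\La)=\HH(\OO,\OO)\times_{\HH(\OO,\DD)^{hL}}\HH(\DD,\DD)^{hL}.$$
By Lemmas \ref{galois} and \ref{point} both maps to $\HH(\OO,\DD)^{hL}$ are
equivalences. Hence so are the projections of $\HH(\La,\La)$ to $\HH(\OO,\OO)$ and to
$$\HH(\DD_T,\DD_T)=\HH(\DD,\DD)^{hL}=C^*(T,k).$$
The ring $R$ is obtained from $k$ by elementary extensions of types $(k,n)$. So
(\ref{fib}) shows by induction that both maps (\ref{zigzag}) are equivalences.

Now $\BB(R)$ is the space of deformations of the constant diagram $k$ indexed by $T$.
Its Hochschild complex is $C^*(T,k)$, and it acts on $\Def_{\DD_T}(R)$ by the tensor
product. The map
$$\BB(R)\times\Def_{\DD_T}(R)\ra\Def_{\DD_T}(R)\times\Def_{\DD_T}(R):
(b,\PP)\mapsto(b\ot\PP,\PP)$$
induces $(u,v)\mapsto(u+v,v)$ on Hochschild complexes. By the same induction it is an
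equivalence.
\end{proof}

\begin{cor}\label{ordinary}
Let $R'\ra R$ be a map of Artinian thickenings of $k$ which is surjective on homotopy
groups. Assume that $\Def_A(R')$ is non-empty. Then every map from a sphere $Y=S^j$,
$j\ge0$, to $\Def_A(R)$ lifts up to homotopy to $\Def_A(R')$.
\end{cor}

\begin{proof}
By the proposition we have to show that $[Y\times T,K(R')]\ra[Y\times T,K(R)]$ is
surjective. The map $K(R')\ra K(R)$ is an infinite loop map, and it is surjective on
homotopy groups. The suspension spectrum of $(Y\times T)_+$ is a wedge of spheres. So
our map is a direct sum of maps $\pi_iK(R')\ra\pi_iK(R)$.
\end{proof}

\begin{rem}
Suppose that $k$ is a complete non-archimedean field and $A$ is the quotient of a
torus with character lattice $N$ by a lattice of periods $Q$. Then $\Ga'=Q\ot\Z_p$ and
$\Ga''=N\ot\Z_p$, so we can take $L=Q\oplus N$. This is the fundamental group of the
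symplectic torus mirror to $A$ (see \cite{KS}): $Q$ comes from the base of the
Lagrangian fibration and $N$ from the fibre.
\end{rem}

\section{Vanishing of the obstructions}

In this section $Y$ denotes a sphere $S^j$, $j\ge0$. The case $j=0$ is enough for the
existence of liftings, and the case $j=1$ will give their classification.

We will twice use the following observation. Let $X$ be smooth and proper over an
ordinary Artinian thickening $R_0$ of $k$, with closed fibre $X_k$. Then for a
thickening $R$ of $R_0$
\begin{equation}\label{marking}
\Def_X(R)=\Def_{X_k}(R)\times_{\Def_{X_k}(R_0)}\{X\}.
\end{equation}
So a map $Y\ra\Def_X(R)$ lifts along $R'\ra R$ as soon as the induced map to
$\Def_{X_k}(R)$ does.

\subsection{Artinian rings}
Let $k$ be as before. We say that a map of Artinian thickenings of $k$ is a {\it small
extension} if it is elementary of some type $(k,n)$ and surjective on homotopy
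groups. Every Artinian thickening is obtained from $k$ by a chain of small
extensions.

\begin{prop}\label{artin}
Let $A$ be any abelian variety over $k$ and let $R'\ra R$ be a small extension. Then
every map $Y\ra\Def_A(R)$ lifts up to homotopy to $\Def_A(R')$.
\end{prop}

\begin{proof}
{\it Step 1.} Let $E$ be an ordinary elliptic curve. Since $\HH^m(E)=0$ for $m\ge3$,
the space $\Def_E(R)$ is non-empty for every Artinian $R$. Taking tensor products we
see that the same is true for $E^g$. So Corollary \ref{ordinary} applies to $E^g$ and
any map which is surjective on homotopy groups.

{\it Step 2.} Assume that $A$ has a principal polarization. Consider the moduli space
over $k$ of principally polarized abelian varieties with a symplectic structure of a
fixed level, at least $3$ and prime to $p$. It is smooth, quasi-projective and
irreducible (\cite{FC}, IV.5.10). Choose in it points $x$ and $x_0$ corresponding to
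$A$ and $E^g$. They have a common affine neighbourhood $\Spec C$ with an \'etale map to
$\Spec k[t]=\Spec k[t_1,\ldots,t_d]$ sending both points to the origin. Let $\Au$ be
the universal abelian scheme over $C$.

For an Artinian $R$ let $R[t]$ be the monoid algebra of $\mathbb N^d$ over $R$. Let
$R_m=R[t]/(t_1^m,\ldots,t_d^m)$ be the algebra of the corresponding pointed monoid.
Both are flat over $R$. The categories of \'etale algebras over $R[t]$ and over $k[t]$
are equivalent (\cite{HA}, 7.5.0.6). Hence $C$ lifts to an \'etale $R[t]$-algebra
$C_R$, and the points $x$ and $x_0$ give maps $C_R\ra R$ and $C_R\ra R_m$. All this is
functorial in $R$. A small extension $R'\ra R$ of type $(k,n)$ gives elementary
extensions $C_{R'}\ra C_R$ and $R'_m\ra R_m$ of types $(C,n)$ and $(k_m,n)$.

We claim that every map $z:Y\ra\Def_\Au(C_R)$ lifts to $C_{R'}$. By Lemma \ref{free}
the class $o(z)$ lies in the finitely generated projective $C$-module
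$H^{n+3}(Y,\HH(\Au))$. Its image under $C\ra k_m$ is the obstruction to lifting the
restriction of $z$ along $R'_m\ra R_m$. This image vanishes by Step 1 and
(\ref{marking}). Thus $o(z)$ vanishes to infinite order at $x_0$. Since $C$ is a
noetherian domain, $o(z)=0$.

Next we claim that every map $y:Y\ra\Def_A(R)$ is homotopic to the specialization at
$x$ of a map $z:Y\ra\Def_\Au(C_R)$. This is clear for $R=k$. Assume it for $R$, and let
$y':Y\ra\Def_A(R')$ be given. Let $y$ be its image over $R$, and choose $z$
specializing to $y$. By the first claim the liftings of $z$ form a non-empty torsor
under $H^{n+2}(Y,\HH(\Au))$. The liftings of $y$ form a torsor under
$H^{n+2}(Y,\HH(A))$. The first group surjects onto the second by Lemma \ref{free}, so
some lifting of $z$ specializes to $y'$. This proves the second claim. The two claims
together give the proposition for $A$.

{\it Step 3.} For arbitrary $A$ we use induction on the length of $R$. Thus we may
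assume that all abelian varieties over $k$ have deformations over $R$. Let
$A'=A^3\times\hat A^4$. By Zarhin's trick \cite{Z} the product $A\times A'$ has a
principal polarization. Choose $\PP'\in\Def_{A'}(R)$. For any $y:Y\ra\Def_A(R)$, Step 2
gives
$$0=o(y\ot\PP')=o(y)\ot1+1\ot o(\PP')$$
in $H^*(Y,\HH(A))\ot\HH^*(A')$. The two terms have degrees $0$ and $n+3$ in the second
factor. Hence $o(y)=0$.
\end{proof}

\subsection{Arbitrary rings}

\begin{prop}\label{general}
Let $R$ be any ring, let $A$ be an abelian scheme over $\pi_0R$ and let $n\ge1$. Then
every map $y:Y\ra\Def_A(\tau_{\le n-1}R)$ lifts up to homotopy to
$\Def_A(\tau_{\le n}R)$.
\end{prop}

\begin{proof}
Write $R$ as a filtered colimit of rings of finite presentation over $\Sph$. The scheme
$A$ and its atlas are defined over $\pi_0$ of one of them. By induction on $n$, using
(\ref{fib}) and Lemma \ref{scheme}, the spaces $\Def_A(\tau_{\le n}R)$ commute with this
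colimit. So we may assume that $R$ is of finite presentation. Then $\pi_0R$ is a
finitely generated ring and all $\pi_iR$ are finitely generated modules over it
(\cite{HA}, 7.2.4.31). We have $o(y)\in H\ot\pi_nR$, where $H=H^{n+3}(Y,\HH(A))$ is a
projective $\pi_0R$-module.

Let $\mathfrak m\subset\pi_0R$ be a maximal ideal. The completion of $R$ at
$\mathfrak m$ is the limit of a tower of $R$-algebras $R^{(m)}$ with the following
properties (\cite{SAG}, 8.1.2.2 and 8.1.2.3). The ring $\pi_0R^{(m)}$ is the quotient of
$\pi_0R$ by an $\mathfrak m$-primary ideal, and all $\pi_iR^{(m)}$ have finite length. In
particular, $\lim_m\pi_nR^{(m)}$ is the completion of $\pi_nR$. Let $R''$ be the
$n$-truncation of the strict henselization of $R^{(m)}$. It is an Artinian thickening
of the algebraic closure of a finite field. The maps $\pi_nR\ra\pi_nR''$, for all
$\mathfrak m$ and $m$, are jointly injective.

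The image of $o(y)$ in $H\ot\pi_nR''$ is the obstruction to lifting the image of $y$
along $R''\ra\tau_{\le n-1}R''$. A composition series of $\pi_nR''$ factors this map into
small extensions. So the image vanishes by Proposition \ref{artin} and
(\ref{marking}). Therefore $o(y)=0$.
\end{proof}

\section{Liftings of the derived category}

From now on $R$ is a ring such that $\pi_iR$ is a torsion group for all $i>0$, and
$R_0=\pi_0R$. We will use the standard fact that a bounded below module over a
connective algebra $\EE$ is zero, resp. perfect, if this is true for its base change
to $\pi_0\EE$ (see \cite{SAG}, 2.7.3.2).

\subsection{Compact generators}
The main point is to lift Koszul complexes through the whole Postnikov tower of $R$.
For infinitesimal deformations over ordinary rings the analogous problem is solved
in \cite{LV}.

\begin{lem}\label{koszul}
Let $\EE$ be a connective associative $R$-algebra such that $C=\EE\ot_RR_0$ is an
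ordinary smooth commutative $R_0$-algebra. Let $Z\subset\Spec C$ be the zero locus of
$f_1,\ldots,f_r$. Then the category of $\EE$-modules with homotopy groups supported on
$Z$ is generated by one perfect module.
\end{lem}

\begin{proof}
For an $R$-algebra $R_1$ let $\mathcal Z(R_1)$ be the Hochschild cochain algebra of
$\EE\ot_RR_1$ over $R_1$. The ring $\pi_0\mathcal Z(R_1)$ is commutative and acts on all
$\EE\ot_RR_1$-modules. The functor $\mathcal Z$ takes the Postnikov squares
(\ref{square}) of $R$ to cartesian squares. We have $\pi_0\mathcal Z(R_0)=C$ and
$$\pi_0\mathcal Z(R_0\oplus\pi_nR[n+1])=C\oplus\bigl(\HH^{n+1}(C,C)\ot\pi_nR\bigr),$$
where the second summand is a torsion ideal of square zero.

Suppose that $z\in\pi_0\mathcal Z(\tau_{\le n-1}R)$ has the image $f+\delta$ in this ring,
and that $N\delta=0$. Then $z^N$ has the image $f^N$, so $z^N$ lifts to
$\tau_{\le n}R$. Repeating this, and replacing the $f_i$ by their powers, we may assume
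that each $f_i$ lifts to an element $z_i\in\pi_0\mathcal Z(\tau_{\le r}R)$.

Now we construct modules $K_0=\EE,K_1,\ldots,K_r$, where $K_i$ is built from finite free
modules in degrees $0,\ldots,i$. The fibre of $K_{i-1}\ra K_{i-1}\ot_R\tau_{\le r}R$ is
$(r+1)$-connective. Hence the action of $z_i$ on the target lifts to an endomorphism
$\varphi_i$ of $K_{i-1}$. Let $K_i$ be the cone of $\varphi_i$. Then $K_r\ot_RR_0$ is the
Koszul complex of $f_1,\ldots,f_r$. The Postnikov filtration of $R$ shows that the
homotopy groups of $K_r$ are supported on $Z$.

Let $F\ne0$ be a module with homotopy groups supported on $Z$. The Postnikov filtration
of $F$ gives a finite filtration of $\pi_j\Hom(K_{i-1},F)$, natural in $K_{i-1}$. Its
graded pieces are subquotients of the groups
$\Ext^s_C(K_{i-1}\ot_RR_0,\pi_{j+s}F)$. On these groups $\varphi_i$ acts as $f_i$, hence
locally nilpotently. So $\varphi_i$ is not invertible on $\Hom(K_{i-1},F)$ unless this
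spectrum is zero. By induction $\Hom(K_r,F)\ne0$.
\end{proof}

Recall that a small idempotent complete stable $R$-linear category with a generator
is {\it proper} if its $\Hom$'s are perfect $R$-modules, and {\it smooth} if its diagonal
bimodule is compact.

Let $X$ be smooth and proper over $R_0$. We use the atlas attached to an affine
covering $U_1,\ldots,U_s$. For $\PP\in\Def_X(R)$ let $\Mod(\PP_\sigma)$ be the stable
category of modules over $\PP_\sigma$, and set
$$D(\PP)=\lim_\sigma\Mod(\PP_\sigma).$$
Let $\Perf(\PP)\subset D(\PP)$ consist of the objects with perfect components.

\begin{prop}\label{smooth}
The category $\Perf(\PP)$ is smooth and proper over $R$, and its formation commutes with
base change. In particular, $\Perf(\PP)\ot_RR_0\simeq\Perf(X)$.
\end{prop}

\begin{proof}
Lifting the free module of rank one we can write $\PP_\sigma=\Proj(\EE_\sigma)$, where
$\EE_\sigma$ is a flat $R$-algebra with $\pi_0\EE_\sigma=\OO(U_\sigma)$. Each transition
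functor is the extension of scalars along a flat map $\EE_\sigma\ra\EE_\tau$. On
homotopy groups it is the restriction from $U_\sigma$ to $U_\tau$. Since the limit is
finite, the objects of $\Perf(\PP)$ are compact in $D(\PP)$.

First we show that $D(\PP)$ has a generator in $\Perf(\PP)$. We follow the induction on
$s$ of \cite{BV}, which does not use properness of $X$. The case $s=1$ is clear. In
general we have
$$D(\PP)=D_1\times_{D_2}\Mod(\EE_{\{s\}}),\qquad D_1=\lim_\sigma\Mod(\EE_\sigma),\qquad
D_2=\lim_\sigma\Mod(\EE_{\sigma\cup\{s\}}),$$
where $\sigma$ runs through the non-empty subsets of $\{1,\ldots,s-1\}$.

The functor $j^*:\Mod(\EE_{\{s\}})\ra D_2$ has the right adjoint
$j_*(F_\sigma)=\lim_\sigma F_\sigma$. Looking at homotopy groups we see that the
$\tau$-component of $j^*j_*(F_\sigma)$ is $\lim_\sigma F_{\sigma\cup\tau}=F_\tau$. So $j^*$
is a localization. By Lemma \ref{koszul} its kernel is generated by a perfect module
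$K$. Let $Q_1$ be a generator of $D_1$ with perfect components. By the localization
theorem of Thomason and Neeman \cite{N}, the image of $Q_1\oplus Q_1[1]$ in $D_2$ is
$j^*Q_2$ for some perfect module $Q_2$.

We claim that $(Q_1\oplus Q_1[1],Q_2)\oplus(0,K)$ is a generator. Let $(F_1,F)$ be right
orthogonal to it. Then $\Hom(K,F)=0$, so $F=j_*j^*F$. It follows that the maps from the
first summand to $(F_1,F)$ are the maps from $Q_1\oplus Q_1[1]$ to $F_1$. Hence $F_1=0$,
and then $F=0$.

Thus $\Perf(\PP)$ is the category of all compact objects of $D(\PP)$. Tensoring over $R$
with a compactly generated category commutes with limits, because such a category is
dualizable. This gives the compatibility with base change, and also the equivalence
$$D(\PP^{op})\ot_RD(\PP)=\lim_{\sigma,\tau}\Mod(\PP^{op}_\sigma\ot_R\PP_\tau).$$
Note that $\Perf(\PP^{op})=\Perf(\PP)^{op}$.

The $\Hom$'s in $\Perf(\PP)$ are bounded below and become perfect over $R_0$. So they are
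perfect over $R$.

Finally, let $\Delta_{\sigma,\tau}$ be the bimodule given by the $\Hom$'s in
$\PP_{\sigma\cup\tau}$. These bimodules are connective, and over $R_0$ they become the
restrictions of the structure sheaf of the diagonal to $U_\sigma\times U_\tau$. Hence
they are perfect and compatible with restriction. So they define a compact object
$\Delta$ of the above limit. The map $(\sigma,\tau)\mapsto\sigma\cup\tau$ is a left
adjoint, so for $Q,Q'\in\Perf(\PP)$ we have
$$\Hom(Q^{op}\boxtimes Q',\Delta)
=\lim_{\sigma,\tau}\Hom(Q'_{\sigma\cup\tau},Q_{\sigma\cup\tau})=\Hom(Q',Q).$$
Thus $\Delta$ is the diagonal bimodule of $\Perf(\PP)$.
\end{proof}

\subsection{Comparison}
A {\it lifting} of $\Perf(X)$ to $R$ is a smooth and proper $R$-linear category $\CC$
together with an equivalence $\CC\ot_RR_0\simeq\Perf(X)$. We denote the space of
liftings by $\Lift_X(R)$. Equivalences of liftings are required to respect the
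identification with $\Perf(X)$.

\begin{prop}\label{compare}
The map $\Def_X(R)\ra\Lift_X(R):\PP\mapsto\Perf(\PP)$ is an equivalence.
\end{prop}

\begin{proof}
Let $\CC$ be smooth and proper over a ring $R'$. Then $\CC$ is dualizable with dual
$\CC^{op}$ (see \cite{AG}, section 3). So for every $R'$-algebra $R_1$ we have
$$\CC\ot_{R'}R_1=\Fun_{R'}(\CC^{op},\Perf(R_1)).$$
Perfect modules satisfy the patching properties of Lemma \ref{patch}. Hence $\CC$ is the
limit of its base changes, both for a square (\ref{square}) and for the Postnikov tower
of $R'$. In other words, the functor sending $\CC$ to the system of its base changes is
fully faithful. Therefore, for an elementary extension of type $(M,n)$ with $n\ge1$, the
map
\begin{equation}\label{mono}
\Lift_X(R')\ra\operatorname{fib}\bigl(\Lift_X(R)\ra\Lift_X(R_0\oplus M[n+1])\bigr)
\end{equation}
is an inclusion of connected components. The same is true for
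$\Lift_X(R)\ra\lim_n\Lift_X(\tau_{\le n}R)$.

Let $M$ be a torsion module and $n\ge1$. Applying (\ref{mono}) twice we embed
$\Lift_X(R_0\oplus M[n])$ as a union of components into
$$\Omega^2\Lift_X(R_0\oplus M[n+2])=\Omega^\infty\HH(X)\ot M[n+2].$$
The composed map from $\Def_X(R_0\oplus M[n])$ is the equivalence of Lemmas
\ref{tangent} and \ref{scheme}. This proves the proposition for $R_0\oplus M[n]$.

Now use induction on $n$. If the proposition holds for $\tau_{\le n-1}R$, then
$\Def_X(\tau_{\le n}R)$ maps by an equivalence to the target of the corresponding map
(\ref{mono}). So it holds for $\tau_{\le n}R$. The same argument applies to the limit
over $n$.
\end{proof}

\subsection{Existence and classification}

\begin{thm}\label{main}
Let $R$ be a connective $E_\infty$-ring such that $\pi_iR$ is torsion for $i>0$. Let $A$
be an abelian scheme of relative dimension $g\ge1$ over $\pi_0R$.

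\noindent (i) The category $\Perf(A)$ has a smooth and proper lifting to $R$. Moreover,
every lifting to a truncation $\tau_{\le n}R$ extends to $R$.

\noindent (ii) For $n\ge1$, the equivalence classes of liftings to $\tau_{\le n}R$ which
induce a given class over $\tau_{\le n-1}R$ form a torsor under
$\HH^{n+2}(A)\ot\pi_nR$. A lifting to $R$ is determined up to equivalence by its base
change to $\tau_{\le2g-2}R$.
\end{thm}

\begin{proof}
Put $\mathcal L_n=\Lift_A(\tau_{\le n}R)$. By Proposition \ref{compare} we have
$\Lift_A(R)=\lim_n\mathcal L_n$, and there are fibre sequences
$$\mathcal L_n\ra\mathcal L_{n-1}\stackrel{o}{\ra}\Omega^\infty\HH(A)\ot\pi_nR[n+3].$$
By Proposition \ref{general} the map $o$ is null-homotopic on every sphere. For $S^0$
this says that $\pi_0\mathcal L_n\ra\pi_0\mathcal L_{n-1}$ is surjective. Since
$\mathcal L_0$ is contractible, (i) follows.

For $S^1$ it says that $\pi_1\mathcal L_{n-1}$ acts trivially on the set of components of
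the fibre of $\mathcal L_n\ra\mathcal L_{n-1}$. This set is a torsor under
$\HH^{n+2}(A)\ot\pi_nR$, which gives the first part of (ii). The $j$-th homotopy group of
the fibre is $\HH^{n+2-j}(A)\ot\pi_nR$, and it vanishes for $n+2-j>2g$. So
$\pi_0\mathcal L_n$ is constant for $n\ge2g-2$, and the groups $\pi_1\mathcal L_n$
stabilize as well. This gives the second part.
\end{proof}

Let $SL_1(R)$ denote the component of the identity in $GL_1(R)$, and let $\Sph_p$ be the
$p$-completed sphere.

\begin{cor}\label{count}
Let $A$ be an abelian scheme of relative dimension $g$ over $\Z_p$. Then the number of
equivalence classes of liftings of $\Perf(A)$ to $\Sph_p$ is
$$\prod_{n\ge1}|\pi_n\Sph_p|^{\binom{2g}{n+2}}.$$
It equals the number of homotopy classes of maps $T^{2g}\ra\mathrm B^2SL_1(\Sph_p)$.
\end{cor}

\begin{proof}
The formula follows from the theorem and Lemma \ref{free}. The suspension spectrum of
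$T^{2g}_+$ is a wedge containing $\binom{2g}{m}$ spheres of each dimension $m$, which
gives the same formula for the second number.
\end{proof}

For example, the derived category of any abelian surface over $\Z_2$ has exactly $32$
liftings, and that of any abelian threefold over $\Z_3$ has exactly $3^6$. In the
ordinary case this equality of numbers comes from an action of B-fields.

\begin{thm}\label{torsor}
In the situation of Theorem \ref{main} assume that $\pi_0R$ is a complete local
noetherian ring with algebraically closed residue field $k$ of characteristic $p$, and
that all $\pi_iR$ are finitely generated modules. If the closed fibre $A_k$ is ordinary
then $\Lift_A(R)$ is a torsor under $\Map(T,\mathrm B^2SL_1(R))$.
\end{thm}

\begin{proof}
Take the tower $R^{(m)}$ from the proof of Proposition \ref{general}, and replace
$R^{(m)}$ by its $m$-truncation. These rings are Artinian. We have
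$\pi_iR=\lim_m\pi_iR^{(m)}$, and $\lim^1$ vanishes. Let $A^{(m)}$ be the base change of $A$
to $\pi_0R^{(m)}$. By induction along the Postnikov towers, using (\ref{fib}) and Lemma
\ref{free}, we get
$$\Lift_A(R)=\Def_A(R)=\lim_m\Def_{A^{(m)}}(R^{(m)}).$$
All these spaces are non-empty by Theorem \ref{main}. By (\ref{marking}) and Proposition
\ref{bfield}, the $m$-th term is a torsor under the fibre of
$\BB(R^{(m)})\ra\BB(\pi_0R^{(m)})$. This fibre is $\Map(T,\mathrm B^2SL_1(R^{(m)}))$. The
actions are compatible, and it remains to pass to the limit.
\end{proof}

\end{document}
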